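\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RNP}{\mathrm{RNP}}

\begin{document}

\title[Norm-distal systems and the geometry of Banach spaces]
{Norm-distal dynamical systems, lattices and the geometry of Banach spaces}
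\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Namioka and Phelps, Ryll-Nardzewski's fixed point theorem
holds for weak$^*$ compact convex sets in the dual of an Asplund space. For a
separable Banach space $V$ we study the class of groups for which the theorem
holds in $V^*$. We show that this class contains a non-elementary hyperbolic
group iff $V$ is Asplund, which gives the converse of the Namioka--Phelps
theorem. It contains a nonamenable group iff $V$ does not contain $\ell_1$.
Between these two conditions lies an infinite hierarchy governed by the rank:
for every $n$ there is a separable space not containing $\ell_1$ in whose dual
a lattice of $\SL_m(\R)$ satisfies Ryll-Nardzewski's theorem iff $m>n$. The
main tool is a Radon--Nikod\'ym property of order $d$, defined by means of the
Radon transform. It yields fixed points for lattices of $\SL_m(\R)$, $m>d$,
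and it follows from a bound on the Vapnik--Chervonenkis dimension. We also
characterize Asplund spaces, and spaces not containing $\ell_1$, by the absence
of chaotic behavior in their duals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Our aim is to show that the geometry of a Banach space can be read off from the
dynamical systems which its dual carries, and that group actions detect
infinitely many natural classes of spaces between the Asplund spaces and the
\emph{Rosenthal spaces} (those which do not contain $\ell_1$).

Glasner and Megrelishvili proved in \cite{GM1} that a compact metric system is
representable on an Asplund space iff it is hereditarily non-sensitive. In
\cite{GM3} they proved that it is representable on a Rosenthal space iff it is
tame. In these theorems the system is given and the space is constructed for
it. Here the space is given, and we ask what it forces on the dynamics.

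Let $V$ be a Banach space. An \emph{affine $G$-system in $V^*$} is a nonempty
weak$^*$ compact convex set $Q\subset V^*$ on which a group $G$ acts by
weak$^*$ continuous affine maps. It is \emph{norm-distal} if
$$
\inf_{g\in G}\|gx-gy\|>0\qquad\text{for all distinct } x,y\in Q.
$$
Isometric actions are the basic example, but in general the maps need not be
norm continuous, nor defined outside $Q$. Denote by $\Fix(V)$ the class of
countable groups $G$ such that every norm-distal affine $G$-system in $V^*$ has
a fixed point. For separable $V$ we prove that
\begin{align*}
V \text{ is Asplund} &\iff F_2\in\Fix(V)
   \iff \Fix(V) \text{ contains all groups},\\
V \text{ is Rosenthal} &\iff F_2\wr\Z\in\Fix(V)
   \iff \Fix(V) \text{ contains a nonamenable group}.
\end{align*}
Our main result concerns the region between these two lines. For every $n\ge1$
there is a separable Rosenthal space $V_n$ such that, for every lattice
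$\Gamma<\SL_m(\R)$, $m\geq 2$,
$$
\Gamma\in\Fix(V_n)\iff m>n .
$$

We briefly recall the background. Amenable groups belong to $\Fix(V)$ for every
$V$, by Day \cite{Day}. All groups belong to $\Fix(V)$ when $V$ is reflexive,
by Ryll-Nardzewski \cite{RN}, and more generally when $V$ is Asplund, by
Namioka and Phelps \cite{NP}. Glasner and Megrelishvili \cite{GM2} derived the
latter theorem from non-sensitivity. They named its conclusion, for semigroups,
the \emph{dual system fixed point property} of $V$, and showed that some
Rosenthal space fails it. We shall see that every separable non-Asplund space
fails it. Nonlinear versions of the two positive results are due to Wi\'snicki
\cite{Wi1,Wi2}. These theorems assume either amenability or some form of the
Radon--Nikod\'ym property. Theorems \ref{t:wreath} and \ref{t:lattice} below
assume neither.

The fixed point theorems for higher rank lattices in \cite{BFGM,Op,LdS} are of
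a different kind. There the space is uniformly convex, and the point is to
prove that orbits are bounded. Here they are bounded from the start, and the
difficulty is that $V^*$ is not separable. A closer analogue is Zimmer's
conjecture (see \cite{BFH}), in which the rank is compared with the dimension
of a manifold. The part of the dimension is played by a new isomorphic
property, the \emph{Radon--Nikod\'ym property of order $d$}. It requires that
the averages over hyperplanes of a bounded weak$^*$ Borel map $\R^d\to V^*$
form a Bochner measurable function. For $d=1$ hyperplanes are points, and this
is the usual Radon--Nikod\'ym property.

Section \ref{s:back} fixes conventions and deals with spaces containing
$\ell_1$. In Section \ref{s:asp} we characterize Asplund spaces, combining
Stegall's Cantor set with the horofunction compactification of a hyperbolic
group. In Section \ref{s:ros} a martingale argument gives a fixed point theorem
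for wreath products and the characterization of Rosenthal spaces. Section
\ref{s:lat} contains the fixed point theorem for lattices. In Section
\ref{s:ex} we verify its hypothesis for spaces generated by families of finite
Vapnik--Chervonenkis dimension and for the James tree space, and we construct
the spaces $V_n$. In Section \ref{s:chaos} we return to chaos and characterize
both classes of spaces by means of a single transformation.

\section{Background}\label{s:back}

Banach spaces are real. \emph{Throughout the paper $V$ is separable.} Thus $V$
is Asplund iff $V^*$ is separable. Apart from $\SL_m(\R)$ and its subgroups,
groups are countable and discrete. For a compact metric space $X$ we write
$M(X)=C(X)^*$, and $P(X)$ is the set of probability measures on $X$.

Bounded subsets of $V^*$ are weak$^*$ metrizable. The word \emph{Borel} refers
to the weak$^*$ topology, and integrals of bounded Borel maps into $V^*$ are
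weak$^*$ integrals. Continuous affine self-maps of a weak$^*$ compact convex
set commute with integrals against probability measures. The norm of $V^*$ is
lower semicontinuous, hence Borel. It follows that a Borel map which is
\emph{essentially separably valued}, that is, takes almost all of its values in
a norm separable set, is Bochner measurable.

If $V$ contains $\ell_1$ then $V^*$ carries every kind of dynamics.

\begin{prop}\label{p:univ}
Suppose that $V$ contains $\ell_1$. Then for every compact metric $G$-space $X$
the affine $G$-system $P(X)$ is isomorphic to a norm-distal affine $G$-system
in $V^*$. In particular $\Fix(V)$ is the class of amenable groups.
\end{prop}

\begin{proof}
By Pe{\l}czy\'nski \cite{Pe}, a separable space containing $\ell_1$ has
$C[0,1]$ as a quotient. By Milutin's theorem $C[0,1]$ is isomorphic to
$C(X\times[0,1])$, which has $C(X)$ as a quotient. The adjoint of a quotient
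map $V\to C(X)$ is a weak$^*$ continuous isomorphic embedding of $M(X)$ in
$V^*$, and $G$ acts isometrically on $M(X)$. Finally, a nonamenable countable
group acts on some compact metric space without an invariant probability
measure.
\end{proof}

\section{Asplund spaces and hyperbolic groups}\label{s:asp}

Let $\Delta=\{0,1\}^{\N}$, and let $[s]\subset\Delta$ be the cylinder of a
finite word $s$. We use the following theorem of Stegall \cite{St}.

\begin{thm}\label{t:stegall}
If $V^*$ is not separable then there are a weak$^*$ continuous embedding of
$\Delta$ in the unit ball of $V^*$ and vectors $v_s\in V$, $\|v_s\|\le2$, such
that the numbers
$\eps_s=\sup_{x\in\Delta}|\langle x,v_s\rangle-1_{[s]}(x)|$ have a finite sum.
\end{thm}

Let $Y$ be a compact space with a sequence $\Pcal=(\Pcal_n)$ of finite clopen
partitions, each refining the preceding one, which together separate points.
The members of the $\Pcal_n$ will be called \emph{cells}. For $\mu\in M(Y)$ put
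$$
\|\mu\|_{\Pcal}=\sup\{|\mu(A)|: A \text{ is a cell}\}.
$$
This is a norm, and $|\mu(\{y\})|\le\|\mu\|_{\Pcal}$ for every $y\in Y$.

\begin{lem}\label{l:embed}
Let $G$ act on $Y$ by homeomorphisms, and suppose that
\begin{equation}\label{e:cells}
\inf_{g\in G}\|g\mu\|_{\Pcal}>0\quad\text{for every nonzero }\mu\in M(Y).
\end{equation}
If $V$ is not Asplund then $P(Y)$ is isomorphic to a norm-distal affine
$G$-system in $V^*$.
\end{lem}

\begin{proof}
For each $n$, code the cells of $\Pcal_n$ by binary words of a common length.
Concatenating the codes embeds $Y$ in $\Delta$ in such a way that every cell is
the trace of a cylinder. Regard $\Delta$ as a subset of $V^*$ by Theorem
\ref{t:stegall}, and define a weak$^*$ continuous operator $J:M(Y)\to V^*$ by
$J\mu=\int x\,d\mu(x)$. For every word $s$ we have
$|\mu([s])|\le2\|J\mu\|+\eps_s\|\mu\|$. A cylinder of length less than $n$ is a
disjoint union of at most $2^n$ cylinders of length $n$. Therefore
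$$
\|\mu\|_{\Pcal}\le 2^{n+1}\|J\mu\|+\|\mu\|\sum_{|s|\ge n}\eps_s
\qquad\text{for every } n.
$$
Apply this to $g\mu$, with $n$ large and independent of $g$. By
\eqref{e:cells} we get $\inf_g\|Jg\mu\|>0$ whenever $\mu\ne0$. So $J$ is
injective, and the action transported to $J(P(Y))$ is norm-distal.
\end{proof}

\begin{prop}\label{p:hyp}
Every non-elementary hyperbolic group $G$ acts on a space $(Y,\Pcal)$ as above
so that \eqref{e:cells} holds and there is no invariant probability measure.
\end{prop}

\begin{proof}
Fix a word metric $d$, put $|g|=d(e,g)$, and let $(x|y)_w$ denote the Gromov
product, with $(x|y)=(x|y)_e$. Choose an integer $\delta$ such that always
$$
(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta,
$$
and such that every geodesic from $x$ to $y$ has a vertex within distance
$(x|y)_w+\delta$ of $w$.

Let $Y$ be the horofunction compactification, that is, the closure in $\Z^G$ of
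the functions $h_x=d(\cdot,x)-|x|$, $x\in G$. The action is
$(gh)(z)=h(g^{-1}z)-h(g^{-1})$. The map $h_x\mapsto x$ extends to a continuous
$G$-map $\pi:Y\to G\cup\partial G$ (see \cite{CP}). As $G$ is non-elementary,
$Y$ has no invariant probability measure. Let $\Pcal_n$ be the partition of $Y$
according to the restriction of $h$ to the ball $B(e,n)$. Put
$$
(g|h)=\tfrac12(|g|-h(g)),\qquad S(g,R)=\{h\in Y:(g|h)\ge|g|-R\}.
$$
Then $(g|h_x)=(g|x)$, the set $S(g,R)$ is clopen, and
\begin{equation}\label{e:gromov}
(g|gh)+(g^{-1}|h)=|g|.
\end{equation}

\smallskip
\noindent{\it Claim:} For every $R\in\N$ there is $N(R)$ such that, for all
$g\in G$, the set $S(g,R)$ meets at most $N(R)$ cells of $\Pcal_{|g|+R}$.

\smallskip
This is the familiar finiteness of cone types; compare \cite{CP}. By density it
suffices to consider functions $h_x\in S(g,R)$. For these, $(e|x)_g\le R$. Let
$|z|\le|g|+R$, so that $(e|z)_g\ge\frac12(d(g,z)-R)$. If $d(g,z)>3R+2\delta$
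then $(e|z)_g>R+\delta$, and hyperbolicity gives $(z|x)_g\le R+\delta$.
Otherwise $(z|x)_g\le d(g,z)\le3R+2\delta$. In both cases a geodesic from $z$
to $x$ meets $B=B(g,3R+3\delta)$. Hence
$$
h_x(z)-h_x(g)=\min_{w\in B}\big(d(z,w)+h_x(w)-h_x(g)\big).
$$
Since $h_x(e)=0$, the cell of $h_x$ is determined by the restriction of
$h_x-h_x(g)$ to $B$. This is an integer valued $1$-Lipschitz function vanishing
at $g$, and the number of such functions on $B$ depends only on $R$. The claim
follows.

If $g$ lies on a geodesic ray from $e$ to $\omega\in\partial G$ then
$\pi^{-1}(\omega)\subset S(g,\delta)$. By the claim, $\pi^{-1}(\omega)$ has at
most $N(\delta)$ points.

Now suppose that $\|g_k\mu\|_{\Pcal}\to0$. We must show that $\mu=0$. This is
clear if $(g_k)$ has a constant subsequence, so we may assume that
$g_k^{-1}\to\omega\in\partial G$. Note that $\mu$ has no atoms.

Let $A$ be a clopen set disjoint from $\pi^{-1}(\omega)$. The numbers
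$(g_k^{-1}|h)$, for $k\in\N$ and $h\in A$, are bounded. Indeed, otherwise there
are $x_j\to\omega$ with $h_{x_j}\in A$, and a limit point of $(h_{x_j})$ lies
in $A\cap\pi^{-1}(\omega)$. Choose a bound $R\in\N$ so large that $A$ is a
union of cells of $\Pcal_R$. Then $g_kA$ is a union of cells of
$\Pcal_{|g_k|+R}$, and $g_kA\subset S(g_k,R)$ by \eqref{e:gromov}. Therefore
$$
|\mu(A)|=|g_k\mu(g_kA)|\le N(R)\,\|g_k\mu\|_{\Pcal}\to0 .
$$
Thus $\mu$ is concentrated on the finite set $\pi^{-1}(\omega)$. Having no
atoms, it vanishes.
\end{proof}

\begin{thm}\label{t:asp}
Let $V$ be a separable Banach space and $G$ a non-elementary hyperbolic group.
The following conditions are equivalent:
\begin{enumerate}
\item $V$ is Asplund.
\item $V$ has the dual system fixed point property of
\cite[Definition 1.9]{GM2}.
\item Every countable group belongs to $\Fix(V)$.
\item $G\in\Fix(V)$.
\end{enumerate}
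\end{thm}

\begin{proof}
$1\Rightarrow2$ is the Namioka--Phelps theorem \cite{NP,GM2}, and
$2\Rightarrow3\Rightarrow4$ are trivial.

$4\Rightarrow1$: Combine Lemma \ref{l:embed} and Proposition \ref{p:hyp}.
\end{proof}

\section{Rosenthal spaces and wreath products}\label{s:ros}

The next lemma is a well known form of the weak Radon--Nikod\'ym property.

\begin{lem}\label{l:compact}
Let $V$ be Rosenthal, $(\Omega,\lambda)$ a probability space and
$F:\Omega\to V^*$ a bounded measurable map. Then the operator
$T:L^2(\lambda)\to V^*$, $Tf=\int fF\,d\lambda$, is compact.
\end{lem}

\begin{proof}
$T$ is the adjoint of the operator $V\to L^2(\lambda)$,
$v\mapsto\langle F,v\rangle$. By Rosenthal's $\ell_1$ theorem every bounded
sequence in $V$ has a weakly Cauchy subsequence. Its image converges pointwise
and boundedly, hence in $L^2(\lambda)$.
\end{proof}

Wreath products are known to behave like amenable groups with respect to
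\emph{separable} dual modules; see Monod \cite{Mo}, who uses the shift on a
product of measure spaces. We use a similar product, with Lemma
\ref{l:compact} in place of separability.

\begin{thm}\label{t:wreath}
If $V$ is Rosenthal then $H\wr\Z\in\Fix(V)$ for every countable group $H$.
\end{thm}

\begin{proof}
Let $t$ be the generator of $\Z$, and write $h_i=t^iht^{-i}$ for $h\in H$. Let
$Q\subset V^*$ be a norm-distal affine system. Fix a probability measure $p$ on
$H$ with full support, and put
$$
P_ix=\sum_{h\in H}p(h)\,h_ix\qquad(x\in Q,\ i\in\Z).
$$
These are commuting continuous affine self-maps of $Q$. By the
Markov--Kakutani theorem their common fixed points form a nonempty compact
convex set. It is $t$-invariant, as $tP_it^{-1}=P_{i+1}$. So there is $x\in Q$
with $tx=x$ and $P_ix=x$ for all $i$.

Let $\xi_1,\xi_2,\dots$ be independent random elements of $H$ with law $p$, and
put
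$$
F_n=(\xi_1)_1(\xi_2)_2\cdots(\xi_n)_n\,x .
$$
Since $P_{n+1}x=x$, this is a martingale with values in $Q$. As $V$ is
separable, it converges almost surely in the weak$^*$ topology to some $F$.
Elements with different subscripts commute, so
$$
\E F=x,\qquad \E(F\mid\xi_i=h)=h_ix .
$$
Fix $h\in H$ and let $f_i=p(h)^{-1}1_{\{\xi_i=h\}}-1$. This is a bounded
orthogonal sequence in $L^2$. By Lemma \ref{l:compact},
$$
\|t^i(hx)-t^ix\|=\|h_ix-x\|=\|\E(f_iF)\|\to0 .
$$
Norm-distality gives $hx=x$. Thus $x$ is fixed by $H$ and $t$, which generate
the group.
\end{proof}

\begin{thm}\label{t:ros}
For a separable Banach space $V$ the following conditions are equivalent:
\begin{enumerate}
\item $V$ is Rosenthal.
\item $F_2\wr\Z\in\Fix(V)$.
\item $\Fix(V)$ contains a nonamenable group.
\end{enumerate}
\end{thm}

\begin{proof}
$1\Rightarrow2$ is a case of Theorem \ref{t:wreath}, $2\Rightarrow3$ is
trivial, and $3\Rightarrow1$ follows from Proposition \ref{p:univ}.
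\end{proof}

\section{Higher Radon--Nikod\'ym properties and lattices}\label{s:lat}

Write $\R^d=\R\times\R^{d-1}$ and $I=[0,1]^{d-1}$. The \emph{Radon transform}
of a bounded Borel map $f:\R^d\to V^*$ is the bounded Borel map
$$
Rf(s,c)=\int_I f(s+c\cdot t,\,t)\,dt,\qquad (s,c)\in\R\times\R^{d-1}.
$$

\begin{defn}\label{d:rnp}
We say that $V^*$ has the \emph{Radon--Nikod\'ym property of order $d$}
($\RNP_d$ for short) if $Rf$ is essentially separably valued for every bounded
Borel map $f:\R^d\to V^*$.
\end{defn}

This is an isomorphic invariant of $V$. For $d=1$ we have $Rf=f$. The Cantor
set of Theorem \ref{t:stegall} is norm discrete, so $\RNP_1$ holds iff $V^*$ is
separable.

The proof of the next theorem starts, as in Margulis' superrigidity theorem,
from Furstenberg's boundary map. When the coefficients are separable one can
continue with Mautner's lemma, as in \cite{BM}. We use $\RNP_d$ to obtain just
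enough separability, along one root subgroup at a time.

\begin{thm}\label{t:lattice}
Suppose that $V^*$ has $\RNP_d$, and let $m>d$. Then every lattice $\Gamma$ in
$L=\SL_m(\R)$ belongs to $\Fix(V)$.
\end{thm}

\begin{proof}
Let $Q\subset V^*$ be a norm-distal affine $\Gamma$-system, and let $P<L$ be
the group of upper triangular matrices. By Furstenberg's theorem
\cite[Proposition 4.3.9]{Z} there is a measurable $\Gamma$-map from $L/P$ to
the probability measures on $Q$. Taking barycenters we get a Borel map
$\Phi:L\to Q$ with
$$
\Phi(gp)=\Phi(g)\quad(g\in L,\ p\in P),\qquad
\Phi(\gamma g)=\gamma\Phi(g)\quad(\gamma\in\Gamma,\ \text{a.e. } g).
$$
Let $E_{ij}$ be the matrix units. We shall prove that for all $1\le k<m$ and
$r\in\R$,
\begin{equation}\label{e:goal}
\Phi\big(g(1+rE_{k+1,k})\big)=\Phi(g)\quad\text{for a.e. } g.
\end{equation}
These matrices together with $P$ generate $L$. So \eqref{e:goal} implies that
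$\Phi$ is almost everywhere constant, and its value is a fixed point.

\smallskip
\noindent{\it Step 1: An abelian subgroup.} Fix $k$ and put $N_0=E_{k+1,k}$.
There are $m-2\ge d-1$ matrices of the forms
$$
E_{ik}\quad(i>k+1),\qquad E_{k+1,j}\quad(j<k).
$$
Choose distinct $N_1,\dots,N_{d-1}$ among them. All products $N_lN_{l'}$
vanish, so
$$
u(s,t)=1+sN_0+\sum_{l=1}^{d-1}t_lN_l
$$
defines a homomorphism $\R^d\to L$. It has two properties.

\begin{enumerate}
\item[(a)] For all $\alpha,\beta>0$ there is a diagonal $a\in P$ with
$a\,u(s,t)\,a^{-1}=u(\alpha s,\beta t)$.
\item[(b)] There is a continuous map $\R^{d-1}\to P$, $c\mapsto p_c$, with
$p_c\,u(s,t)\,p_c^{-1}=u(s+c\cdot t,t)$.
\end{enumerate}

Property (a) holds because the index pairs of $N_0,\dots,N_{d-1}$ are the edges
of a tree. For (b) put $M_l=E_{k+1,i}$ if $N_l=E_{ik}$, and $M_l=-E_{jk}$ if
$N_l=E_{k+1,j}$. Then $1+c_lM_l\in P$. Conjugation by this matrix sends $N_l$
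to $N_l+c_lN_0$, and it fixes $N_0$ and the remaining $N_{l'}$. Take
$p_c=\prod_l(1+c_lM_l)$.

Write $u(s)=u(s,0)$, and define a Borel map $y:L\to Q$ by
$$
y(g)=\int_I\Phi(g\,u(0,t))\,dt .
$$
By Fubini's theorem $y(\gamma g)=\gamma y(g)$ for all $\gamma\in\Gamma$ and
almost all $g$.

\smallskip
\noindent{\it Step 2: Norm continuity in the mean.} We claim that for every
$r\in\R$ and almost every $g\in L$,
\begin{equation}\label{e:mean}
\lim_{j\to\infty}\int_0^1
\big\|y(g\,u(s+2^{-j}r))-y(g\,u(s))\big\|\,ds=0 .
\end{equation}
The set $A$ of those $g$ which satisfy \eqref{e:mean} is Borel. For $g\in L$
put $f_g(s,t)=\Phi(g\,u(s,t))$. By (b) and the $P$-invariance of $\Phi$,
$$
y(gp_c\,u(s))=\int_I\Phi\big(g\,u(s+c\cdot t,t)\,p_c\big)\,dt=Rf_g(s,c).
$$
By $\RNP_d$, for almost every $c$ this is a bounded Bochner measurable function
of $s$. Translation is continuous in the Bochner space
$L^1_{\mathrm{loc}}(\R;V^*)$. Thus for every $g$ we have $gp_c\in A$ for almost
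every $c$. By Fubini's theorem there is $c$ such that $gp_c\in A$ for almost
every $g$. Hence $A$ is conull.

\smallskip
\noindent{\it Step 3: Invariance of $y$.} Put
$$
\theta_r(g)=\inf_{\gamma\in\Gamma}\|\gamma y(g)-\gamma y(g\,u(r))\| .
$$
This bounded Borel function is almost everywhere left $\Gamma$-invariant. Let
$\Theta(r)$ be its integral over $\Gamma\backslash L$, with respect to the
finite right invariant measure.

Choose $a$ as in (a) with $\alpha=2$ and $\beta=1$. Then $y(ga)=y(g)$ and
$a\,u(r/2)=u(r)\,a$. So $\theta_{r/2}(ga)=\theta_r(g)$, and
$\Theta(r/2)=\Theta(r)$. Let $D$ be a Borel fundamental domain for $\Gamma$.
Using right invariance once more we get
\begin{align*}
\Theta(r)=\Theta(2^{-j}r)
&=\int_D\int_0^1\theta_{2^{-j}r}(g\,u(s))\,ds\,dg\\
&\le\int_D\int_0^1\big\|y(g\,u(s))-y(g\,u(s+2^{-j}r))\big\|\,ds\,dg .
\end{align*}
The last expression tends to $0$, by \eqref{e:mean} and dominated convergence.
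So $\theta_r=0$ almost everywhere. By norm-distality,
\begin{equation}\label{e:yinv}
y(g\,u(r))=y(g)\quad\text{for a.e. } g.
\end{equation}

\smallskip
\noindent{\it Step 4: Invariance of $\Phi$.} Choose $b_\eps$ as in (a) with
$\alpha=1$ and $\beta=\eps$, and put
$$
y_\eps(g)=y(gb_\eps)=\int_I\Phi(g\,u(0,\eps t))\,dt .
$$
As $b_\eps$ commutes with $u(r)$, the map $y_\eps$ also satisfies
\eqref{e:yinv}. For every $v\in V$ we have
$\langle y_\eps,v\rangle\to\langle\Phi,v\rangle$ in $L^1_{\mathrm{loc}}(L)$ as
$\eps\to0$. Since $V$ is separable, \eqref{e:goal} follows.
\end{proof}

\begin{cor}\label{c:ros}
If $V^*$ has $\RNP_d$ for some $d$ then $V$ is Rosenthal.
\end{cor}

\begin{proof}
The nonamenable group $\SL_{d+1}(\Z)$ belongs to $\Fix(V)$. Apply Proposition
\ref{p:univ}.
\end{proof}

\section{Examples and the rank hierarchy}\label{s:ex}

As in \cite{GM1,GM3}, we obtain Banach spaces from families of functions by the
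construction of Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{DFJP}. Let $X$
be a compact metric space and $\Fcal$ a nonempty subset of the unit ball $B$ of
$C(X)$. Let $W$ be the absolutely convex hull of $\Fcal$ and $\|\cdot\|_k$ the
gauge of $2^kW+2^{-k}B$. Put
$$
V(\Fcal)=\Big\{v\in C(X):\|v\|^2:=\sum_{k\ge1}\|v\|_k^2<\infty\Big\},
$$
and let $j:V(\Fcal)\to C(X)$ be the inclusion.

The space $V(\Fcal)$ is the diagonal in the $\ell_2$-sum of the spaces
$(C(X),\|\cdot\|_k)$. Hence it is separable, and $j^*M(X)$ is norm dense in
$V(\Fcal)^*$. Its unit ball contains $W$ and lies in the closure of each set
$2^kW+2^{-k}B$. With $|\mu|_{\Fcal}=\sup_{h\in\Fcal}|\mu(h)|$, this gives
\begin{equation}\label{e:dfjp}
|\mu|_{\Fcal}\le\|j^*\mu\|\le2^k|\mu|_{\Fcal}+2^{-k}\|\mu\|
\qquad(\mu\in M(X),\ k\ge1).
\end{equation}
A homeomorphism of $X$ which preserves $\Fcal$ induces a linear isometry of
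$V(\Fcal)$.

By a \emph{kernel} we mean a bounded Borel map $z\mapsto\mu_z$ from $\R^d$ to
the positive measures on $X$. Its Radon transform is denoted by
$$
\mu^{s,c}=\int_I\mu_{(s+c\cdot t,\,t)}\,dt .
$$

\begin{lem}\label{l:kernel}
Suppose that for every kernel the measures $\mu^{s,c}$ lie, for almost all
$(s,c)$, in a $|\cdot|_{\Fcal}$-separable set. Then $V(\Fcal)^*$ has $\RNP_d$.
\end{lem}

\begin{proof}
Let $f$ be a Borel map from $\R^d$ to the unit ball of $V(\Fcal)^*$, and let
$0<\eps<1$. Consider the triples $(x,\mu^+,\mu^-)$ in which $\|x\|\le1$, the
$\mu^\pm$ are positive measures of mass at most $N$, and
$\|x-j^*(\mu^+-\mu^-)\|\le\eps$. They form a compact metrizable set. So the
projection onto the set $D_N$ of first coordinates has a Borel section. The
compact sets $D_N$ increase, and they cover the unit ball.

Composing $f$ with the section on $f^{-1}(D_N)$, and taking zero elsewhere, we
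obtain two kernels $\mu^\pm_z$. Put $f_N(z)=j^*(\mu_z^+-\mu_z^-)$. By the
hypothesis and \eqref{e:dfjp}, $Rf_N$ is essentially separably valued. Now
$\|f-f_N\|\le1$, and at each point $\|f-f_N\|\le\eps$ for large $N$. Hence
$\limsup_N\|Rf-Rf_N\|\le\eps$ everywhere. Let $\eps\to0$ along a sequence.
\end{proof}

Our first criterion says that a family of dimension less than $d$ gives
$\RNP_d$.

\begin{thm}\label{t:vc}
Let $d\ge2$. Suppose that for every $\mu\in P(X)$ there is $\kappa<d$ such that
$\Fcal$ can be covered by $O(\eps^{-\kappa})$ balls of radius $\eps$ in
$L^1(\mu)$. Then $V(\Fcal)^*$ has $\RNP_d$. Consequently $\Fix(V(\Fcal))$
contains all lattices in $\SL_m(\R)$, $m>d$.
\end{thm}

By Haussler's bound \cite{Ha}, the hypothesis holds whenever the
Vapnik--Chervonenkis dimension of the family of subgraphs of $\Fcal$ is less
than $d$.

\begin{proof}
Fix a kernel and a bounded box $\Omega$ of parameters $(s,c)$. Let
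$K\subset\R^d$ be a compact set containing all points $(s+c\cdot t,t)$ with
$(s,c)\in\Omega$ and $t\in I$. Put $\mu=\int_K\mu_z\,dz$.

By Oberlin and Stein \cite{OS}, the classical Radon transform maps
$L^{(d+1)/d}(\R^d)$ boundedly into $L^{d+1}$ of the space of hyperplanes. Apply
this to the bounded function $1_K(z)\,\mu_z(|h-h'|)$, where $h,h'\in\Fcal$. We
get a constant $C$ such that
$$
\|\mu^{s,c}(h)-\mu^{s,c}(h')\|_{L^{d+1}(\Omega)}
\le C\|h-h'\|_{L^1(\mu)}^{d/(d+1)}=:\rho(h,h').
$$
Let $\Fcal_0$ be a countable uniformly dense subset of $\Fcal$. Its covering
numbers for the pseudometric $\rho$ satisfy
$N(\eps)^{1/(d+1)}=O(\eps^{-\kappa/d})$, which is integrable at $0$. This is
the hypothesis of Pisier's chaining theorem for processes with increments in
$L^{d+1}$ (see \cite[Section 11.1]{LT}). As $\Fcal_0$ is countable, that
theorem shows that $h\mapsto\mu^{s,c}(h)$ is uniformly continuous on
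$(\Fcal_0,\rho)$ for almost every $(s,c)\in\Omega$.

The uniformly continuous functions on a totally bounded space form a separable
space in the supremum norm. Exhaust the parameter space by boxes, and apply
Lemma \ref{l:kernel} and Theorem \ref{t:lattice}.
\end{proof}

Next we construct the spaces for which Theorem \ref{t:lattice} is sharp. Let
$n\ge2$ and let $X$ be the projective space of $\R^n$. Linear subspaces of
$\R^n$ are identified with the corresponding subsets of $X$. Put
$$
\Fcal_n=\{q'/q:\ q,q' \text{ are quadratic forms},\ 0\le q'\le q,\
q \text{ is positive definite}\}
$$
and $V_n=V(\Fcal_n)$. The family $\Fcal_n$ is $\mathrm{GL}_n(\R)$-invariant and
separates the points of $X$.

\begin{prop}\label{p:proj}
$V_n^*$ has $\RNP_n$.
\end{prop}

\begin{proof}
For a nonzero subspace $Z$, let $M_Z$ be the set of positive measures on $Z$
which vanish on every proper subspace of $Z$. Call a countable family $\Wcal$
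of subspaces, containing $\R^n$, \emph{adapted} to a positive measure $\mu$ if
for every subspace $Z$ the set
$$
Z_{\Wcal}=Z\setminus\bigcup\{W\in\Wcal:W\subset Z\}
$$
is $\mu$-null.

\smallskip
\noindent{\it Claim 1:} $M_Z$ is $|\cdot|_{\Fcal_n}$-separable.

\smallskip
The set $M_Z$ is separable and metrizable in the weak$^*$ topology. So it is
enough to show that if $\mu_k\to\mu$ in $M_Z$ and $h_k=q'_k/q_k\in\Fcal_n$,
then $\mu_k(h_k)-\mu(h_k)\to0$ along a subsequence. Normalize so that the
restriction of $q_k$ to $Z$ has trace one. We may assume that $q_k\to q\ne0$
and $q'_k\to q'$ on $Z$. Then $h_k\to q'/q$ uniformly on compact subsets of
$Z\setminus\ker q$, and $\mu(\ker q)=0$. Choose a continuous $\chi:Z\to[0,1]$,
with compact support in $Z\setminus\ker q$, such that $\mu(1-\chi)<\eps$. The
functions $\chi h_k$ converge uniformly, so
$\limsup|\mu_k(h_k)-\mu(h_k)|\le2\eps$.

\smallskip
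\noindent{\it Claim 2:} The measures to which a given $\Wcal$ is adapted form a
$|\cdot|_{\Fcal_n}$-separable set.

\smallskip
For $W\in\Wcal$ let $W^\circ$ consist of the points of $W$ which lie in no
member of $\Wcal$ properly contained in $W$. The sets $W^\circ$ cover $X$. If
$Z\subsetneq W$ then $Z\cap W^\circ\subset Z_{\Wcal}$. So each measure in
question is the sum of a norm convergent series of elements of the sets $M_W$,
$W\in\Wcal$. Now use Claim 1.

\smallskip
\noindent{\it Claim 3:} Every finite positive measure $\mu$ has an adapted
family.

\smallskip
Suppose that $\Wcal$ is a countable family such that $\mu(Z_{\Wcal})=0$
whenever $\dim Z<k$. For distinct subspaces $Z,Z'$ of dimension $k$ the set
$Z_{\Wcal}\cap Z'_{\Wcal}$ is contained in $(Z\cap Z')_{\Wcal}$, so it is null.
Hence only countably many $Z$ of dimension $k$ have $\mu(Z_{\Wcal})>0$. Add
them to $\Wcal$ and continue by induction. At the end add $\R^n$.

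\smallskip
Now fix a kernel on $\R^n$, and let $\Wcal$ be adapted to
$\mu=\int\mu_z\,e^{-|z|}dz$. By Claim 2 and Lemma \ref{l:kernel} it remains to
prove the following.

\smallskip
\noindent{\it Claim 4:} $\Wcal$ is adapted to $\mu^{s,c}$ for almost all
$(s,c)$.

\smallskip
For $1\le k\le n-1$ consider the Borel set
$$
E_k=\{(p_0,\dots,p_k)\in X^{k+1}:\ p_0\in Z_{\Wcal},\text{ where }
Z=\mathrm{span}(p_1,\dots,p_k)\}.
$$
By Fubini's theorem $\mu^{\otimes(k+1)}(E_k)=0$. Hence
$(\mu_{z_0}\otimes\dots\otimes\mu_{z_k})(E_k)=0$ for almost all
$(z_0,\dots,z_k)$. As $k\le n-1$, almost every tuple
$(t_0,\dots,t_k)\in I^{k+1}$ is affinely independent. For such a tuple the
linear map $(s,c)\mapsto(s+c\cdot t_i)_{i=0}^k$ is onto $\R^{k+1}$, so
preimages of null sets are null. Integrating over the $t_i$, we find that for
almost all $(s,c)$ the measure $\nu=\mu^{s,c}$ satisfies
\begin{equation}\label{e:null}
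\nu^{\otimes(k+1)}(E_k)=0\qquad(1\le k\le n-1).
\end{equation}
Suppose that $\Wcal$ is not adapted to such a $\nu$. Choose $Z$ of least
dimension $k$ with $\nu(Z_{\Wcal})>0$. Then $k\le n-1$, because
$\R^n\in\Wcal$. For $Z'\subsetneq Z$ the set
$Z_{\Wcal}\cap Z'\subset Z'_{\Wcal}$ is $\nu$-null. So almost every $k$-tuple
of points of $Z_{\Wcal}$ spans $Z$, and almost every point of
$(Z_{\Wcal})^{k+1}$ lies in $E_k$. This contradicts \eqref{e:null}.
\end{proof}

Put also $V_1=\R$.

\begin{thm}\label{t:main}
For every $n\ge1$ the space $V_n$ is separable and Rosenthal. For a lattice
$\Gamma<\SL_m(\R)$, $m\ge2$, the following conditions are equivalent:
\begin{enumerate}
\item $m>n$.
\item $\Gamma\in\Fix(V_n)$.
\item For every action of $\Gamma$ on $V_n$ by linear isometries, every
nonempty invariant weak$^*$ compact convex subset of $V_n^*$ contains a fixed
point.
\end{enumerate}
\end{thm}

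\begin{proof}
The space $V_n^*$ has $\RNP_n$, trivially for $n=1$ and by Proposition
\ref{p:proj} for $n\ge2$. So $V_n$ is Rosenthal by Corollary \ref{c:ros}, and
$1\Rightarrow2$ by Theorem \ref{t:lattice}. The implication $2\Rightarrow3$ is
trivial.

$3\Rightarrow1$: Suppose that $m\le n$. Embed $\SL_m(\R)$ in
$\mathrm{GL}_n(\R)$ as a diagonal block, and let $X'\subset X$ be the
projective space of $\R^m$. Then $\Gamma$ acts on $V_n$ by linear isometries,
and $Q=j^*P(X')$ is invariant. The action of $\Gamma$ on $X'$ is strongly
proximal \cite{Fu}; that is, every orbit closure in $P(X')$ contains a point
mass. So a fixed point of $Q$ would have the form $j^*\delta_p$. Since
$\Fcal_n$ separates points, $p\in X'$ would be fixed by $\Gamma$, contrary to
the Borel density theorem.
\end{proof}

\begin{cor}\label{c:chain}
Let $\Ccal_n$ be the class of separable spaces $V$ such that $\Fix(V)$ contains
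all lattices in $\SL_m(\R)$, for all $m>n$. Then, among separable spaces,
$$
\mathrm{Asplund}=\Ccal_1\subsetneq\Ccal_2\subsetneq\Ccal_3\subsetneq\cdots
\subsetneq\bigcup_n\Ccal_n\subsetneq\mathrm{Rosenthal}.
$$
\end{cor}

\begin{proof}
The equality follows from Theorem \ref{t:asp}, as $\SL_2(\Z)$ is a
non-elementary hyperbolic group. The last inclusion follows from Theorem
\ref{t:ros}. By Theorem \ref{t:main},
$V_{n+1}\in\Ccal_{n+1}\setminus\Ccal_n$. The $\ell_2$-sum of all the $V_n$ is
Rosenthal, and its dual contains each $V_n^*$ isometrically and weak$^*$
continuously. So it lies in no $\Ccal_n$.
\end{proof}

The first gap in this chain is already witnessed by a classical space.

\begin{prop}\label{p:jt}
Let $JT$ be the James tree space. Then $JT^*$ has $\RNP_2$. Thus $\Fix(JT)$
contains $\SL_3(\Z)$, but no non-elementary hyperbolic group.
\end{prop}

\begin{proof}
By Lindenstrauss and Stegall \cite{LS}, $JT$ is a separable Rosenthal space,
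and $JT^*$ has a separable closed subspace $B$ such that $JT^*/B$ is isometric
to a nonseparable Hilbert space. Let $f:\R^2\to JT^*$ be bounded and Borel.
Enlarging $B$, we may assume that it contains the separable set
$\{\int\varphi f:\varphi\in L^1(\R^2)\}$.

Let $[x,x']$ be the inner product of the classes of $x$ and $x'$ in $JT^*/B$.
It is a Borel function of $(x,x')$, because the distance to $B$ is an infimum
of countably many lower semicontinuous functions. By Odell and Rosenthal
\cite{OR}, every element of $JT^{**}$ is the pointwise limit of a bounded
sequence from $JT$. In particular each functional $[x,\cdot\,]$ commutes with
weak$^*$ integrals.

By the choice of $B$, for each $x$ we have $[x,f(z')]=0$ for almost all $z'$.
Hence $[f(z),f(z')]=0$ for almost all $(z,z')$. As in Claim 4 above, it follows
that
$$
[Rf(s,c),Rf(s,c)]=\int_0^1\!\!\int_0^1[f(s+ct,t),f(s+ct',t')]\,dt\,dt'=0
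$$
for almost all $(s,c)$. So $Rf$ takes almost all of its values in $B$. The last
assertion follows from Theorems \ref{t:lattice} and \ref{t:asp}.
\end{proof}

\begin{remark}
Cocompact lattices in $\mathrm{Sp}(k,1)$, $k\ge2$, are hyperbolic and have
Kazhdan's property (T). So property (T) does not account for Theorem
\ref{t:lattice}.
\end{remark}

\section{Chaos in dual spaces}\label{s:chaos}

Huang \cite{Hu} showed that invariant measures of tame systems have discrete
spectrum. The first part of the next theorem gives the same conclusion for
actions which are merely norm-distal, and shows that this conclusion
characterizes Rosenthal spaces. A \emph{cascade} is a $\Z$-system.

\begin{thm}\label{t:chaos}
Let $V$ be a separable Banach space.
\begin{enumerate}
\item The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $V$ is Rosenthal.
\item[(b)] Every invariant probability measure of a norm-distal affine system
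in $V^*$ has discrete spectrum.
\item[(c)] Every norm-distal affine cascade in $V^*$ has zero topological
entropy.
\end{enumerate}
\item $V$ is Asplund iff every minimal subsystem of a norm-distal affine
cascade in $V^*$ is distal.
\end{enumerate}
\end{thm}

\begin{proof}
1. (a) $\Rightarrow$ (b): Let $\lambda$ be an invariant probability measure on
a norm-distal affine $G$-system $Q$, and let $\mathcal K$ be its Kronecker
$\sigma$-algebra. Take $v\in V$ with $|v|\le\frac12$ on $Q$, and put
$f=v-\E(v\mid\mathcal K)$. Then $|f|\le1$ and $\int f\,d\lambda=0$. So the
points
$$
x_\pm=\int(1\pm f(x))\,x\,d\lambda(x)
$$
belong to $Q$. Let $T$ be the compact operator of Lemma \ref{l:compact} for
$F(x)=x$. By the invariance of $\lambda$,
$$
gx_+-gx_-=2T(f\circ g^{-1})\qquad(g\in G).
$$
By the Jacobs--de Leeuw--Glicksberg decomposition, $0$ lies in the weak closure
of the orbit of $f$. Hence $\inf_g\|gx_+-gx_-\|=0$, and therefore $Tf=0$. Thus
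$\|f\|_2^2=\langle Tf,v\rangle=0$. So every $v\in V$ is
$\mathcal K$-measurable, and these functions generate the Borel
$\sigma$-algebra of $Q$.

(b) $\Rightarrow$ (c): Use the variational principle.

(c) $\Rightarrow$ (a): Apply Proposition \ref{p:univ} to the full shift.

2. The direct implication is contained in \cite[Lemmas 1.2 and 1.3]{GM2}. For
the converse let $(S,Y)$ be a Sturmian subshift. It is minimal and not distal,
and it has a factor map onto an irrational rotation which is injective outside
a countable set. By Lemma \ref{l:embed} it suffices to check \eqref{e:cells}
for some choice of $\Pcal$.

Suppose that $\|S^{k_i}\mu\|_{\Pcal}\to0$. Then $\mu$ has no atoms, and
$S^{k_i}\mu\to0$ in the weak$^*$ topology. Let $\nu$ be the image of $\mu$ on
the circle. Rotations do not change the absolute values of its Fourier
coefficients, so $\nu=0$. As $\mu$ vanishes on countable sets, $\mu=0$.
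\end{proof}

We close with two questions which our methods leave open.

\begin{problem}
By Theorem \ref{t:asp}, $\SL_2(\Z)\in\Fix(V)$ iff $V^*$ has $\RNP_1$. For
$d\ge2$, does $\SL_{d+1}(\Z)\in\Fix(V)$ imply that $V^*$ has $\RNP_d$?
\end{problem}

\begin{problem}
It follows from Theorem \ref{t:asp} that an arbitrary Banach space is Asplund
iff all of its separable subspaces have the dual system fixed point property.
Must a nonseparable space which itself has this property be Asplund?
\end{problem}

\end{document}
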